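# Compactness for the Yamabe and Q-curvature problems on real-analytic manifolds in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schoen's compactness conjecture for the Yamabe problem and its Q-curvature analogue fail for smooth metrics in dimensions $n\ge25$. We prove that both hold in every dimension for real-analytic metrics, with no assumption on the energy of the solutions. The same is true for GJMS operators of every order, under the usual hypotheses on the Green function and the mass.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n>2k$. Let $P$ be its GJMS operator of order $2k$, scaled so that $P1=1$ on the unit sphere. It is the conformal Laplacian for $k=1$ and the Paneitz operator for $k=2$. Conformal metrics of constant positive Q-curvature of order $2k$ correspond to solutions of
$$Pu=u^p,\quad u>0,\qquad\text{where } a=\tfrac{n-2k}{2},\quad p=\tfrac{n-a}{a}.\tag{1}$$
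The standard hypotheses are the following. The mass is defined in Section 2.

* **(G)** $\ker P=0$ and the Green function $G$ is positive.
* **(M)** The mass is positive at every point where the Weyl tensor satisfies $\nabla^jW=0$ for $0\le j\le a-2$.

**Known results.** For $k=1$, Schoen [20] conjectured that the solution set of (1) is compact unless $M$ is conformal to the round sphere. Khuri, Marques and Schoen [12] proved this for $n\le24$, given the positive mass theorem, which is now available in all dimensions [5, 13]. Brendle [3] and Brendle and Marques [4] found smooth counterexamples for $n\ge25$. In the same range, Marques [18] disproved Schoen's Weyl vanishing conjecture.

For $k=2$, Wei and Zhao [21] found counterexamples for $n\ge25$, and Gong, Kim and Wei [8] proved compactness for $n\le24$. The latter authors recently found the sharp dimension at every order under (G) and (M) [9, 10]. For example, it is $2k+16$ when $k\ge18$. Above these dimensions, compactness was known for locally conformally flat metrics and under nonvanishing conditions on the Weyl tensor; see [16, 19, 20].

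**New results.** We show that for analytic metrics there is no critical dimension.

**Theorem 1.** Assume (G) and $n\ge2k+5$. Let $u_i$ solve (1), with $u_i(x_i)\to\infty$ and $x_i\to o$. If $g$ is real-analytic near $o$, then $\nabla^jW(o)=0$ for $0\le j\le a-2$, and the mass at $o$ is not positive.

**Theorem 2.** Let $(M,g)$ be real-analytic. In each of the following cases, the solutions of (1) are bounded above and below by positive constants and form a compact subset of $C^\infty(M)$.

1. $k=1$, $n\ge3$, the Yamabe constant is positive, and $M$ is not conformal to the round sphere.
2. $k=2$, $n\ge5$, the Yamabe constant is positive, $Q_g\ge0$, $Q_g\not\equiv0$, and $M$ is not conformal to the round sphere.
3. $k\ge1$, $n>2k$, and (G) and (M) hold.

For example, Schoen's conjecture holds for every positive-time slice of a Ricci flow on a closed manifold, since these metrics are analytic [1].

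**Method.** In high dimensions, blow-up might involve towers and clusters with unboundedly many bubbles. We do not describe these configurations. We view the centre and scale of a bubble as a point of hyperbolic space and select one extremal bubble.

Using subanalytic geometry, we construct a barrier function with strictly convex superlevel sets (Section 3). The energy of a single bubble decreases along its gradient (Section 4). We then move spheres through the sublevel sets until they first meet the solution, and show that the contact occurs at a standard bubble (Section 5). The rest of the solution pulls this bubble in the same direction as the curvature does, so it cannot be in equilibrium (Section 6).

The reduced energy and the weighted sup norms follow [3, 21]. The link with the second variation at the sphere comes from [2, 9, 10]. The integral form of the reflection method is due to Chen, Li and Ou [6] and Y. Y. Li [15].

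## 2. Preliminaries

Until Section 7 we assume (G) and $n\ge2k+5$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$.

### Bubbles

For $z=(x_z,\lambda)$ in the hyperbolic half-space $\mathbb R^n\times(0,\infty)$, put
$$m_z(x)=\frac{|x-x_z|^2+\lambda^2}{2\lambda},\qquad U_z=m_z^{-a},\qquad \omega_z(x)=\frac{\big(2\lambda(x-x_z),\,|x-x_z|^2-\lambda^2\big)}{|x-x_z|^2+\lambda^2}\in S^n.$$
Then $\lambda\nabla_zU_z=aU_z\omega_z$. If $z'$ lies at hyperbolic distance $r$ from $z$ in the unit direction $\sigma$, then
$$m_{z'}/m_z=\cosh r-(\sinh r)\,\sigma\cdot\omega_z.\tag{2}$$

Let $I\mu(x)=c_0\int|x-w|^{-2a}d\mu(w)$, with $c_0$ chosen so that $I(U_z^p)=U_z$. We allow a mass at infinity, whose potential is a constant.

The *sphere picture at $z$* uses the variable $\omega=\omega_z(x)$, replaces a function $u$ by $u/U_z$, and replaces a measure $\mu$ by $U_z\mu$. It turns $I$ into the operator $K$ on $S^n$ with kernel $c_0|\omega-\omega'|^{-2a}$.

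The operator $K$ is compact and injective, $K1=1$, and its $1/p$-eigenspace is spanned by the components of $\omega$. It maps finite measures to $L^s$ for some $s>1$, and it maps $L^s$ to $C^1$ for large $s$. The weight $\tau=(1+|x-x_z|^2/\lambda^2)^{1/2}$ is comparable to the inverse distance from the north pole. Hence
$$K\tau\lesssim1,\qquad K\tau^s\lesssim\tau^s\quad(0\le s<n).\tag{3}$$
For a vector field $Y$, we write $\mathcal D_Y=Y\cdot\nabla+\frac an\operatorname{div}Y$.

### Charts and the mass

Fix coordinates $y$ centred at $o$ in which $g$ is analytic and $g(0)$ is the identity. For $\xi$ near $0$, let $\Theta_\xi$ be a smooth family of conformal normal charts of high order at $\xi$ [14]. We take $d\Theta_\xi(0)=g(\xi)^{-1/2}$, and the conformal factor equal to $1$ to first order at $\xi$.

The multiple of $\Theta_\xi^*g$ with determinant one is $e^h$, where
$$h=\sum_{j=2}^nH_j+O(|x|^{n+1}),\qquad \operatorname{tr}H_j=0,\qquad H_j(x)x=0.$$
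Here $H_j=H_j(\xi)$ is homogeneous of degree $j$ in $x$, and its coefficients are analytic in $\xi$. We give $H_j$ weight $j$, and set $H_a=0$ if $a\notin\mathbb Z$. No nonzero $H_j$ is $O(n)$-invariant, so *invariant polynomials in $H$ have no linear terms*. Moreover,
$$|\partial_\xi H_j|\lesssim\sum_{l\le j+1}|H_l|\qquad(j<n).\tag{4}$$
Indeed, $\partial_\xi H_j$ is a smooth function of the $(j+1)$-jet of $g$ at $\xi$, and it vanishes on jets of conformally flat metrics. Replacing $h$ by $0$ produces such a jet, at distance $O(\sum_{l\le j+1}|H_l|)$.

The classical parametrix construction gives the following expansion for the Green function in this chart and conformal gauge:
$$G_\xi(x,w)=\frac{c_0}{|x-w|^{2a}}\Big(1+\sum_{j=2}^{2a}E_j(x,w)+O\big((|x|+|w|)^{2a+\frac12}\big)\Big)+E_*\log|x-w|+A(\xi).\tag{5}$$
Each $E_j$ is homogeneous of degree $j$, is $O((|x|+|w|)^j)$, and is a universal $O(n)$-equivariant polynomial of weight $j$ in $H$. We normalize $E_{2a}(0,\cdot)$ to have mean zero on spheres. The number $E_*$ is an invariant polynomial of weight $2a$, and $A$ is smooth. All $\xi$-derivatives of $G_\xi$ are $O(|x-w|^{-2a})$.

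Suppose that $H_j(\xi)=0$ for $j\le a$, or equivalently that $\nabla^jW(\xi)=0$ for $j\le a-2$. Then all invariant polynomials of weight between $1$ and $2a$ vanish at $\xi$. So the mean of $G_\xi(0,\cdot)$ over $|w|=r$ is $c_0r^{-2a}+A(\xi)+o(1)$. The number $A(\xi)$ is the *mass* at $\xi$.

### Three quoted results

**(Q1)** The linearized Weyl operator $\mathcal W$ at the Euclidean metric is injective on tensors $\sum H_j$ as above [2].

**(Q2)** At the round sphere, the fixed-volume second variation of $\int P1$ along a transverse traceless (TT) tensor $h$ is at most $-c\|h\|_{H^k}^2$. The first variation of $P1$ along $h$ vanishes pointwise.

For $k=1$ this is classical. For $k=2$ it follows from the case $k=1$, because $\int Q=\int(c_1\mathrm{Scal}^2-c_2|\mathring{\mathrm{Ric}}|^2)$ with $c_1,c_2>0$, and the variation of $\mathring{\mathrm{Ric}}$ is $\frac12(\nabla^*\nabla+2)h$. For general $k$, the second variation is a polynomial of degree $k$ in $\nabla^*\nabla$ [9, Theorem 2] and is negative on TT tensors [10].

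**(Q3) Preparation theorem** ([17]; see [7, §2] for this form). Here and below, "subanalytic" means globally subanalytic. Let finitely many subanalytic functions of $(x,t)\in\mathbb R^m\times\mathbb R$ be given, together with a finite subanalytic partition of their domain. The partition has a finite refinement into graphs and bands over subanalytic subsets of $\mathbb R^m$. On each band there is a subanalytic centre $\theta(x)\ne t$ such that each function has the form
$$b_0(x)|t-\theta|^{r_0}\;\mathcal U\big(b_1(x)|t-\theta|^{r_1},\dots,b_l(x)|t-\theta|^{r_l}\big).$$
The $b_j$ are subanalytic and the $r_j$ are rational. The arguments of $\mathcal U$ are bounded, and $\mathcal U$ is analytic and nonzero on the closure of their range.

## 3. A barrier adapted to analytic functions

Put $\ell(t)=t\log(1/|t|)$, with $\ell(0)=0$.

**Proposition 3.** Let $\mathcal F$ be a finite set of functions analytic near $o$. There is a $C^1$ function $\Phi$ near $o$ with the following properties, where $X=\nabla_g\Phi$ and $s=|y'-y|$.

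* **(a)** $\Phi(0)=0$, $\Phi(y)\ge|y|^2$, and $|d\Phi(y')-d\Phi(y)|\lesssim s\log(1/s)$.
* **(b)** $\Phi(y')\le\Phi(y)+d\Phi(y)(y'-y)+(\frac12+o(1))s^2\log(1/s)$ as $y,y'\to0$.
* **(c)** $|Xf-\ell(f)|\lesssim|f|$ for all $f\in\mathcal F$.

The sharp constant in (b) is essential in Section 5.

A *test system* on a subanalytic set consists of a finite partition into subanalytic $C^1$ manifolds and finitely many subanalytic functions that are $C^1$ on each piece. A family of vectors is *admissible* if each vector $v$ is tangent to the piece containing its base point and
$$|df(v)-\ell(f)|\le C|f|\tag{6}$$
for all functions $f$ of the system, with one constant $C$. Test systems can be combined, or restricted to subsets, by refining the partitions.

**Lemma 4 (lifting).** For each test system $\mathcal T$ on $\mathcal A\subset\mathbb R^m\times\mathbb R^l$ there is a test system $\mathcal T'$ on $\mathbb R^m$ with this property. If $(x,t)\in\mathcal A$ and $v$ is $\mathcal T'$-admissible at $x$, then some $(v,w)$ is $\mathcal T$-admissible at $(x,t)$. Its constant depends only on $\mathcal T$ and the constant of $v$.

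*Proof.* By induction we may take $l=1$. Apply (Q3). On a graph $t=\theta(x)$, put the functions $f(x,\theta(x))$ into $\mathcal T'$ and take $w=d\theta(v)$. On a band, put the $b_j$ into $\mathcal T'$ and take $w=d\theta(v)+\ell(t-\theta)$. Choose the partition compatible with the bases and so that these functions and $\theta$ are $C^1$ on its pieces.

Condition (6) is preserved by products and powers, so it holds for each $b_j|t-\theta|^{r_j}$. A bounded function satisfying (6) has bounded derivative along the vector. Thus $\mathcal U$ has bounded derivative along $(v,w)$. Since $|\mathcal U|\approx1$, it also satisfies (6). ∎

*Proof of Proposition 3.* By the Janet–Cartan theorem, a neighbourhood of $o$ embeds analytically and isometrically in some $\mathbb R^m$, $m>n$, with $o$ mapped to $0$. We work with compact subanalytic sets $Z\ni0$ in $\mathbb R^m$, of dimension less than $m$ and diameter at most $1$. Each carries a test system $\mathcal T$.

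**Step 1: removing a sheet.** Let $Z\neq\{0\}$ have dimension $j$. Up to a set of smaller dimension, $Z$ is a finite union of graphs of analytic subanalytic maps with bounded derivative, defined on open subsets of $j$-planes. Order the sets $Z$ first by $j$, then by the least number of graphs needed.

Take one of these graphs; if $j=0$, take a point other than $0$. Remove from its base a closed nowhere dense subanalytic set $E$ containing the boundary of the base. Call the remaining graph $S$. We choose $E$ so that $S$ avoids $0$ and the closure of the rest of $Z$, and lies locally in a single piece of $\mathcal T$. Then $Z'=Z\setminus S$ is compact and precedes $Z$ in the order.

Apply (Q3) in each base variable, and add to $E$ the boundaries of the cells and the closed graphs of the centres. This gives $|\nabla f|\lesssim|f|/\operatorname{dist}(\cdot,E)$ for any prescribed finite set of subanalytic functions. We prescribe the functions of $\mathcal T$ and the first two derivatives of the graphing map.

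Put $\delta=\operatorname{dist}(\cdot,Z')$, and let $\Pi(x)$ be the orthogonal projection onto $T_xS$. On $S$ we have $\delta\lesssim\operatorname{dist}(\cdot,E)$, with the latter measured in the base. Hence near each $x\in S$ the sheet is a graph over a ball of radius $c\delta(x)$, and
$$|\nabla_S\Pi|\lesssim\delta^{-1},\qquad|\nabla_S^2\Pi|\lesssim\delta^{-2},\qquad|\nabla_Sf|\lesssim|f|/\delta\quad(f\in\mathcal T).\tag{7}$$

**Step 2: a function for each sheet.** Let $\tilde\delta\approx\delta$ be a regularized distance. On the tube $\{\operatorname{dist}(\cdot,S)<c\tilde\delta\}$, the nearest-point projection $\pi$ onto $S$ is well defined. Put $t(x)=x-\pi(x)$ and
$$\Phi_S=\tfrac12|t|^2\,\chi(|t|/\tilde\delta)\log(\tilde\delta/|t|)\ge0,$$
where $\chi$ is a cutoff equal to $1$ near $0$ and supported in $[0,c)$. Let $\Pi_S=\Pi\circ\pi$ in the tube. Outside it, set $\Phi_S=0$ and $\Pi_S=0$.

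By (7), $Dt=\mathrm{Id}-\Pi_S+O(|t|/\delta)$. The gradient $\nabla\Phi_S$ is $O(\delta)$, vanishes on $Z$, and differs from $t\chi\log(\tilde\delta/|t|)$ by a Lipschitz field. For $s=|x'-x|$ we claim that
$$\nabla\Phi_S(x')-\nabla\Phi_S(x)=\log\frac{\operatorname{dist}(x,Z')+s}{\operatorname{dist}(x,Z)+s}\,(\mathrm{Id}-\Pi_S(x))(x'-x)+O(s).\tag{8}$$
If $s+\operatorname{dist}(x,S)\gtrsim\delta(x)$, both sides are $O(s)$. Otherwise write $t=t(x)$ and $t'=t(x')$. Then (8) follows from
$$t'-t=(\mathrm{Id}-\Pi_S(x))(x'-x)+O\big(s(|t|+s)/\delta\big)$$
and the elementary estimate
$$t'\log\frac{\delta}{|t'|}-t\log\frac\delta{|t|}=(t'-t)\log\frac\delta{|t|+s}+O(s).$$

**Step 3: the induction.** We construct a chain $\{0\}=Z_1\subset\dots\subset Z_L=Z$, with sheets $S_l=Z_l\setminus Z_{l-1}$ as in Step 1 and $S_1=\{0\}$. We also construct a function
$$\Phi=\tfrac12|x|^2\log(1/|x|)+\sum_{l\ge2}\Phi_{S_l}+\Psi,\qquad\Psi\in C^{1,1},\quad\Psi=O(|x|^2).$$
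Write $X=\nabla\Phi$, $d_l=\operatorname{dist}(\cdot,Z_l)$, $d_0=1$, $\Pi_l=\Pi_{S_l}$ and $\Pi_1=0$. We require:

* **(I)** The vectors $X(x)+e$, for $x\in S_l$, $e\in T_xS_l$ and $|e|\le d_{l-1}(x)$, are admissible.
* **(II)** $|(\mathrm{Id}-\Pi_l(x))\Pi_j(x')|\lesssim|x-x'|/d_{j-1}(x')$ for $x\in S_l$, $x'\in S_j$ and $j\le l$.

By (8), any function of this form satisfies, on bounded sets,
$$X(x')-X(x)=\sum_l\log\frac{d_{l-1}(x)+s}{d_l(x)+s}\,(\mathrm{Id}-\Pi_l(x))(x'-x)+O(s).\tag{9}$$

For $Z=\{0\}$, take $\Psi=0$. Otherwise write $Z=Z'\cup S$ as in Step 1. Equip the set of pairs $(x',x)\in Z'\times S$ with a test system containing $\mathcal T$ in the variable $x$, the entries of $\Pi(x)$, and the coordinates of $x-x'$. Lemma 4 gives a test system on $Z'$, which we combine with the restriction of $\mathcal T$. The induction hypothesis gives $\Phi'$ and $X'=\nabla\Phi'$.

Each vector $v$ in (I) at $x'\in Z'$ now has a lift $w\in T_xS$ at each $x\in S$. These lifts are $\mathcal T$-admissible and satisfy
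$$w-v=(x-x')\log(1/|x-x'|)+O(|x-x'|),\qquad|\partial_w\Pi|\lesssim1.\tag{10}$$
Subtracting the lifts of $X'(x')+e$ and $X'(x')$ shows that $e$ is within $O(|x-x'|)$ of $T_xS$. This proves (II) between $S$ and the earlier sheets. For two points of $S$, (II) follows from (7).

Now fix $x\in S$ and a nearest point $x'\in Z'$, say $x'\in S_l$. Then $x-x'\perp T_{x'}S_l$. If $x$ is in the tube of an earlier sheet $S_j$, then $j\le l$, and (II) gives
$$|\Pi_j(x)(x-x')|\lesssim\delta\,\frac{d_j(x)}{d_{j-1}(x)},\qquad|(\mathrm{Id}-\Pi(x))\Pi_j(x)|\lesssim\frac{d_j(x)}{d_{j-1}(x)}.\tag{11}$$
The logarithms in (9) telescope, and $r\log(1/r)$ is bounded on $(0,1]$. So (9) and the first bound in (11) give
$$X'(x)-X'(x')=(x-x')\log(1/\delta)+O(\delta).$$
By (10), $X'(x)=w+O(\delta)$, where $w$ is the lift of $X'(x')$.

Thus the normal field $N=(\mathrm{Id}-\Pi)X'$ on $S$ is $O(\delta)$. For a unit tangent vector $e$, almost everywhere on $S$,
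$$\partial_eN=(\mathrm{Id}-\Pi)\partial_eX'-(\partial_e\Pi)w-(\partial_e\Pi)(X'-w).$$
The first term is bounded by (9) and the second bound in (11). The second is bounded by (10), since $(\partial_e\Pi)w=(\partial_w\Pi)e$ by symmetry of the second fundamental form. The third is bounded by (7).

Hence $N$, extended by zero on $Z'$, is Lipschitz on $Z$. By (7) and $|N|\lesssim\delta$, we also have $|N(x)\cdot(x''-x)|\lesssim|x''-x|^2$ for $x,x''\in Z$. Whitney's extension theorem gives $\Psi_S\in C^{1,1}$ with $\Psi_S=0$ and $\nabla\Psi_S=-N$ on $Z$.

Put $\Phi=\Phi'+\Phi_S+\Psi_S$. On $Z'$ we have $X=X'$. On $S$, the vector $X=\Pi X'=w+O(\delta)$ is tangent to $S$. So (I) follows from (7).

**Step 4: conclusion.** Let $Z$ be a small compact subanalytic neighbourhood of $o$ in $M$, with $\mathcal F\subset\mathcal T$. Then $X$ is tangent to $M$, so it is the intrinsic gradient, and (c) holds. The matrix in (9) is symmetric, with eigenvalues in $[0,\log(1/s)+C]$. This gives the modulus of continuity in (a), and integration along segments gives (b). Finally, $\Phi\ge\frac12|x|^2\log(1/|x|)-C|x|^2$. ∎

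## 4. The energy of one bubble

Fix a sufficiently small $r_1>0$. For $z=(\xi,\lambda)$ near $(0,0)$, work on the ball $\mathcal B=\{|x|<2r_1\}$ in the chart $\Theta_\xi$. Write $U=U_{(0,\lambda)}$, $\omega=\omega_{(0,\lambda)}$ and $T=\log(1/\lambda)$. We solve for $\hat u$ and $\mathbf c\in\mathbb R^{n+1}$:
$$\hat u=\int_{\mathcal B}G_\xi(\cdot,w)\hat\rho(w)\,dw,\qquad\hat\rho=\hat u^p+U^p\,\mathbf c\cdot\omega,\qquad\int_{\mathcal B}U^p\omega\,\hat u=0.\tag{12}$$

In the sphere picture, $\mathcal B$ is the complement of a cap of measure $O(\lambda^n)$. The kernel is that of $K$ times $1+E$, where $|E|\lesssim r_1^2$. The operator
$$\mathcal L(\phi,\mathbf c)=\Big(\phi-pK\phi-K(\mathbf c\cdot\omega),\ \int\omega\phi\Big)$$
is invertible on $L^\infty\times\mathbb R^{n+1}$. By the implicit function theorem, (12) has a unique small solution $(\phi,\mathbf c)$, where $\hat u=U(1+\phi)$, and $\|\phi\|_\infty+|\mathbf c|\lesssim r_1^2$. All its derivatives in $(\xi,\log\lambda)$, taken at fixed $x$, are bounded. Define the *energy deficit*
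$$F(z)=\frac kn\Big(|S^n|-\int_{\mathcal B}\hat u^{p+1}\Big).$$

**Lemma 5.** We have $|\phi|\lesssim\lambda^2\tau^2$, $|\mathbf c|\lesssim\lambda^2$, and
$$F=\sum_{2\le j<2a}f_j\lambda^j+f_*\lambda^{2a}T+\big(f_{2a}+\kappa_1A(\xi)\big)\lambda^{2a}+\mathcal R.\tag{13}$$
Here $\kappa_1>0$, and $f_j$, $f_*$ are universal invariant polynomials in $H(\xi)$ of weights $j$ and $2a$. The remainder satisfies $|\mathcal R|+|\partial_\xi\mathcal R|+|\lambda\partial_\lambda\mathcal R|\lesssim\lambda^{2a+1/8}$.

Moreover, there is $\kappa_2>0$ such that for each vector $\mathbf w$ at $z$, with horizontal part written in the frame $d\Theta_\xi(0)$,
$$dF(\mathbf w)=-\kappa_2\lambda^{-1}\,\mathbf c\cdot\mathbf w+O\big(|\mathbf w|(|\mathbf c|+\lambda^n)\big).\tag{14}$$

*Proof.* Set $\phi=-1$ on the cap, and $E=-1$ when either variable is in the cap. There $\lambda\tau\gtrsim1$, so the expansion of $E$ given by (5) remains valid, with remainder $O((\lambda\tau+\lambda\tau')^{2a+1/2})$. On all of $S^n$,
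$$\mathcal L(\phi,\mathbf c)=\Big(K\big[(1+\phi)^p-1-p\phi\big]+K_E\big[(1+\phi)^p+\mathbf c\cdot\omega\big],\ 0\Big),\tag{15}$$
where $K_E$ has the kernel of $K$ multiplied by $E$.

By (3), $\mathcal L$ is invertible for the norm $\sup|\phi|/\tau^s$ when $0\le s<n$. Also, a factor $(\tau+\tau')^j$ in the kernel raises this weight by at most $j$, provided $s+j<n$. Take $s=2$ and absorb the nonlinear term, using $|\phi|\lesssim r_1^2$ off the cap. This gives the first two bounds.

The right side of (15) is at least quadratic in $(\phi,\mathbf c,E)$, apart from $K_E1$. So each substitution of an expansion of $(\phi,\mathbf c)$ into (15) improves its order by two, until the remainder in (5) is reached. We obtain
$$\phi=\sum_{j=2}^{2a}\lambda^j\phi_j+\lambda^{2a}T\phi_*+O\big(\lambda^{2a+1/4}\tau^{2a+1/2}\big).$$
The coefficients are equivariant polynomials in $H$ of the corresponding weights, except for a term linear in $A$ in $\phi_{2a}$. Since $2a+\frac12<n$, we can integrate and get (13) with $|\mathcal R|\lesssim\lambda^{2a+1/4}$. All derivatives of $\mathcal R$ in $(\xi,\log\lambda)$ are bounded, so interpolation gives the stated derivative bounds.

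Up to an additive constant, $-F$ is the value of
$$\int\hat u\hat\rho-\frac12\iint G_\xi\,\hat\rho\hat\rho-\frac1{p+1}\int\hat u^{p+1}-\mathbf c\cdot\int U^p\omega\,\hat u,$$
and (12) says that this expression is stationary in $(\hat u,\hat\rho,\mathbf c)$. Hence $A$ contributes $\frac12A(\int U^p)^2$ to $F$ at leading order, so $\kappa_1>0$.

Stationarity also gives $\partial_\lambda F=\mathbf c\cdot\int\partial_\lambda(U^p\omega)\hat u$. For horizontal $\mathbf w$, conformal covariance gives $\partial_{\mathbf w}G_\xi=(\mathcal D_Y^x+\mathcal D_Y^w)G_\xi$, where $Y=\mathbf w+O(|\mathbf w||x|)$ is the smooth velocity field of the charts. Thus $dF(\mathbf w)=\int\hat\rho\,\mathcal D_Y\hat u$.

The part $\int\hat u^p\mathcal D_Y\hat u$ is a boundary term of size $O(|\mathbf w|\lambda^n)$. In the other part, integrate by parts. Now insert $\hat u=U(1+O(\lambda^2\tau^2))$ in both derivatives and use $\lambda\nabla_zU_z=aU_z\omega_z$. This gives (14), with $\kappa_2=a|S^n|/(n+1)$. ∎

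**Lemma 6.** The quadratic part of $\sum_{j<2a}f_j$, restricted to $(H_j)_{j<a}$, is a positive definite form $\mathsf q$. If $a\in\mathbb Z$, the quadratic part of $f_*$, restricted to $H_a$, is a positive definite form $\mathsf q_*$.

*Proof.* Let $H=\sum_{j\le a}H_j$ and let $\chi$ be a cutoff equal to $1$ near $0$. The metric $e^{t\chi H}$ defines a smooth conformal class on $S^n$. For small $t$, solve (12) on the whole sphere, with no cap removed. The proof of Lemma 5 gives (13) for the resulting deficit $F^\sharp$, with $tH$ in place of $H$. By interpolation, this expansion can be differentiated twice in $t$.

In the sphere picture we have metrics $g_t$ with first variation $h=(\chi H)(\lambda\,\cdot)$, and solutions $v_t$. Up to a constant, $-F^\sharp$ is the value at $v_t^{2/a}g_t$ of the functional $\frac12\int P1-\frac1{p+1}\mathrm{Vol}$. This functional is diffeomorphism invariant and is critical at the round metric.

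Decompose the first variation of $v_t^{2/a}g_t$ into $h^{TT}$, a Lie derivative, and a pure trace. By the linearization of (12) and (Q2), the pure trace is a first spherical harmonic times the metric, so it is also a Lie derivative. Now (Q2), Hardy's inequality and $\mathcal W h^{TT}=\mathcal Wh$ give
$$\partial_t^2F^\sharp\big|_{t=0}\gtrsim\int_{S^n}\tau^{2k}|h^{TT}|^2\gtrsim\sum_{r=1,2,4,\dots}r^{-2a}\big\|\mathcal W(h(r\,\cdot))\big\|^2_{H^{-2}(\{1<|x|<2\})}.$$

Take $H=\sum_{j<a}\lambda^{-j}H_j'$ and let $\lambda\to0$. The left side tends to $2\mathsf q(H')$, and by (Q1) the term $r=1$ is $\gtrsim|H'|^2$. Next take $H=H_a$. The left side is $\lambda^{2a}(2\mathsf q_*(H_a)T+O(1))$, and the right side is $\gtrsim\lambda^{2a}T|H_a|^2$. ∎

Apply Proposition 3 to the analytic functions $f_j(H(\xi))$ and $f_*(H(\xi))$. For $\eta>0$, define the vector field
$$\mathcal V(\xi,\lambda)=\big(X(\xi),\ (1+\eta)\lambda T\big).$$

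**Proposition 7.** Suppose that $H_j(0)\ne0$ for some $j\le a$, or that $A(0)>0$. If $\eta$ is small enough, then near $(0,0)$,
$$\mathcal VF\ \gtrsim\ T\big(\lambda|dF|+\lambda^{2a}\big).$$

*Proof.* Put $J=(\lambda^jH_j)_{j<a}$ and $\mathcal S=|J|^2+\lambda^{2a}(1+T|H_a|^2)$. Then $\lambda^j|H_j|\lesssim\mathcal S^{1/2}$ for every $j$. Each monomial of $f_j$ or $f_*$ has at least two factors.

In $f_j\lambda^j$ with $j<2a$, every monomial not belonging to $\mathsf q(J)$ is
$$O\big(|J|^3+|J||H_a|\lambda^a+|J|\lambda^{a+1/2}\big)=o(\mathcal S).$$
In $f_*\lambda^{2a}T$, every monomial not belonging to $\mathsf q_*$ is $O(|J|\lambda^{a+1/2}T)=o(\mathcal S)$. Hence each term of (13) is $O(\mathcal S)$, and
$$F=\mathsf q(J)+\mathsf q_*(H_a)\lambda^{2a}T+(f_{2a}+\kappa_1A)\lambda^{2a}+o(\mathcal S).$$

If $H_j(0)\neq0$ for some $j\le a$, then $\lambda^{2a}=o(\mathcal S)$. Otherwise $f_{2a}+\kappa_1A\to\kappa_1A(0)>0$. In both cases Lemma 6 gives $F\ge c\mathcal S$. By (4), we also have $\lambda|dF|\lesssim\mathcal S$.

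Let $b$ be any explicit term of (13). Proposition 3(c) gives
$$\mathcal Vb=\ell(b)+O(\eta T+\log T)\,\mathcal S.$$
For the last term this needs only the smoothness of its coefficient. Since $|b|\lesssim\mathcal S$, we have $\ell(b)=b\log(1/\mathcal S)+O(\mathcal S)$. Summing over the terms,
$$\mathcal VF=F\log(1/\mathcal S)+O(\eta T+\log T)\,\mathcal S,$$
with constants independent of $\eta$. Finally $\log(1/\mathcal S)\ge T$, so $\mathcal VF\gtrsim T\mathcal S$ for small $\eta$. ∎

The next two sections prove the opposite inequality at a blow-up point. They use only properties (a) and (b) of $\Phi$.

**Proposition 8.** Suppose that $u_i(x_i)\to\infty$ and $x_i\to o$. For each $\eta\in(0,1)$ there is a sequence $z\to(0,0)$ along which
$$\mathcal VF\le o(T)\,\lambda|dF|+C\lambda^{n-1}.$$

## 5. Moving spheres and the extremal bubble

We write $u=u_i$ and pass to subsequences freely. Constants are independent of $i$.

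### 5.1 A flat equation

For a *base* $\xi$ near $0$, use the affine chart $x=g(\xi)^{1/2}(y-\xi)$. Fix a small $r_0$. For a function $f$ on $M$, let $f^\flat$ be the measure with density $\kappa_0f$ on $|w|<r_0$, where
$$\kappa_0(w)=c_0^{-1}|w|^{2a}G(0,w)\sqrt{\det g}=1+O(|w|),$$
together with a mass at infinity whose potential is $\int_{M\setminus\{|w|<r_0\}}G(0,w)f\,dv_g$. Then
$$Gf=If^\flat+O(|x|)\,I|f|^\flat\qquad(|x|\le r_0/2).\tag{16}$$
Indeed, $|x-w|^{2a}G(x,w)$ equals $c_0+O(|x|+|w|)$, and its $x$-gradient is bounded for $|x|\le|w|/2$. For $w$ outside the chart, $G(\cdot,w)$ is smooth and bounded below.

Put $\mu=(u^p)^\flat$ and $\tilde u=I\mu$. We may assume $r_1\ll r_0$. On $|x|<r_1$ we then have $u/\tilde u=1+O(|x|)\in[0.9,1.1]$, and
$$\mu=\kappa\tilde u^p\,dx+\mu_{\rm far}.$$
Here $\kappa=1+O(|x|)\in[\frac12,2]$ for $|x|<r_1$, and $\kappa=0$ elsewhere. The measure $\mu_{\rm far}\ge0$ is supported in $|x|\ge r_1$.

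For a ball $B=B(q,R)$, let $x^*=\iota_B(x)$ be the inversion in $\partial B$. Put
$$d(x)=\frac{R^2-|x-q|^2}{2R},\qquad\tilde u_B(x)=\Big(\frac R{|x-q|}\Big)^{2a}\tilde u(x^*).$$
Let $\mu^*$ be the Kelvin transform of the part of $\mu$ outside $B$, so that $\mu^*\ge\kappa(w^*)\tilde u_B^p\,dw$. For $x\in B$,
$$\tilde u_B(x)-\tilde u(x)=\int_B\Gamma(x,w)\,d(\mu^*-\mu)(w).\tag{17}$$
With $D^2=|x-w|^2+4d(x)d(w)$, the kernel is
$$\Gamma(x,w)=c_0\big(|x-w|^{-2a}-D^{-2a}\big)\approx|x-w|^{-2a}\frac{d(x)d(w)}{D^2}.$$

### 5.2 The first bad ball

Consider pairs $(\xi,B)$ with $|\xi|\le r_2$ and $B\subset\{|x|\le r_2\}$, where $r_2\ll r_1$. Put
$$\varphi(x)=|x|+d(x)+(\max u)^{-1/a}\le1.$$
The pair is *good* if $\tilde u\le(1+\varphi)\tilde u_B$ on $B\setminus\{q\}$. It is *bad* if $\tilde u\ge(1+\varphi)\tilde u_B$ at some point of $\overline B\setminus\{q\}$. A pair can be both.

If all sub-balls of $B$ are good, then for $x,w\in B$,
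$$\tilde u(w)\le2\Big(1+\frac{4|x-w|}{d(w)}\Big)^{2a}\tilde u(x),\qquad\tilde u(w)\lesssim d(w)^{-a}.\tag{18}$$
For the first bound, use the ball of radius $d(w)/4$ that contains $w$ and whose inversion maps $w$ to $x$. This bound and $\tilde u\ge I(\kappa\tilde u^p)$ give $\tilde u(w)\gtrsim d(w)^{2k}\tilde u(w)^p$, which is the second.

Define the *level* of $(\xi,B)$ as the maximum of
$$\Phi_\xi(y,t)=\Phi(y)+|y-\xi|^2+(1+\eta)\int_0^t\ell(t')\,dt'$$
over the half-ball $\{|x-q|^2+t^2\le R^2,\ t\ge0\}$.

For fixed $u$, the function $\tilde u$ is uniformly continuous and lies between positive constants. So very small balls are not bad, and the bad pairs form a compact set. By (18) and blow-up at $o$, there are bad pairs with level tending to $0$.

**From now on, $(\xi,B)$ is a bad pair of least level.** By (a), $\xi\to0$ and $B$ shrinks to $0$. Shrinking a ball strictly lowers its level. By continuity, *every pair whose level is at most that of $(\xi,B)$ is good*.

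Let $\zeta=(x_\zeta,\lambda)$ be a maximum point of $\Phi_\xi$ on the half-ball. It lies on the hemisphere. Also $\lambda>0$, because rising to height $t$ from $\partial B$ gains at least $\frac12t^2\log(1/t)$ and loses only $O(t^2)$.

Put $T=\log(1/\lambda)$, $\Lambda=(1+\eta)T$ and $V=\nabla\Phi_\xi(\zeta)$, the gradient in $(x,t)$. Then
$$V=\Lambda\big(\zeta-(q,0)\big),\qquad|V|=\Lambda R\to0.$$
Extend $d$ and $m_z$ to the half-space by adding $t^2$ to $|x-q|^2$ and to $|x-x_z|^2$. For $z=(x,t)$ near the origin,
$$\Phi_\xi(z)-\Phi_\xi(\zeta)\le-|V|d(z)-\tfrac14|z-\zeta|^2+\lambda^{2+\eta/2}.\tag{19}$$
To see this, note that $-|V|d(z)=V\cdot(z-\zeta)+\frac\Lambda2|z-\zeta|^2$. In the horizontal variables use (b), treating separately the cases $|x-x_\zeta|\ge\lambda^{1+\eta/2}$ and $|x-x_\zeta|<\lambda^{1+\eta/2}$. In the vertical variable use $\int_\lambda^tt'\log(t'/\lambda)\,dt'\ge\frac14(t-\lambda)^2$.

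For any $z''$ we have $m_{z''}\ge t$, and so $|z-\zeta|^2=2\lambda(m_\zeta-t)\ge2\lambda(m_\zeta-m_{z''})$. Consequently the balls
$$\Big\{|V|d+\vartheta\Big[\tfrac\lambda2(m_\zeta-m_{z''})-\lambda^{2+\eta/2}\Big]>0\Big\},\qquad0\le\vartheta\le1,\tag{20}$$
and all their sub-balls are good with base $\xi$. For $\vartheta=1$ this follows from (19). For other $\vartheta$, the half-ball lies in the union of those for $\vartheta=0$ and $\vartheta=1$.

### 5.3 Concentration and approximate symmetry

**Lemma 9.** There is $x_1\in B$ such that, with $s=d(x_1)$ and $\varphi_1=\varphi(x_1)$,
$$\tilde u(x_1)\approx s^{-a},\qquad\int_B\Gamma(x_1,w)\,d|\mu^*-\mu|(w)\lesssim\varphi_1s^{-a}.\tag{21}$$

*Proof.* Put $e(w)=\varphi(w)R/|w-q|$. Since $|w^*|\lesssim e(w)$, we have $\kappa(w^*)\ge1-Ce(w)$. As $B$ is good,
$$\kappa(w^*)\tilde u_B^p-\kappa\tilde u^p\ge-Ce\,\tilde u^p.\tag{22}$$
Since $\varphi$ is Lipschitz and $d(x)\lesssim\min(D,\varphi(x))$,
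$$\Gamma(x,w)e(w)\lesssim\varphi(x)\,|x-w|^{-2a}\,\frac{d(w)}D\,\frac R{|w-q|}.$$
Let $E_\delta=\{w\in B:\ \tilde u(w)d(w)^a\le\delta\text{ or }|w-q|\le\delta R\}$. We claim that, uniformly in $x\in B$,
$$\int_B\Gamma e\,\tilde u^p\lesssim\varphi(x)\tilde u(x),\qquad\int_{E_\delta}\Gamma e\,\tilde u^p\le o_{\delta\to0}(1)\,\varphi(x)\tilde u(x).\tag{23}$$

On $|w-q|\le R/2$, (18) gives $\tilde u(w)^p\lesssim\tilde u(x)R^{-2k}(\tilde u(w)d(w)^a)^{p-1}$. Both claims follow for this region, because
$$\int_{|w-q|<r}|x-w|^{-2a}|w-q|^{-1}dw\lesssim r^{2k-1}.$$

On $|w-q|>R/2$, the first claim follows from $I(\kappa\tilde u^p)\le\tilde u$. For the second, fix $\delta'>0$. The part where $d(w)\le\delta'D$ contributes $O(\delta')\varphi(x)\tilde u(x)$. On the rest of $E_\delta$, (18) gives
$$\tilde u(w)\le C_{\delta'}\min\big(\tilde u(x),\,\delta|x-w|^{-a}\big).$$
So this part contributes at most $C_{\delta'}\delta^{p-1}\varphi(x)\tilde u(x)$. This proves (23).

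Since $B$ is bad, there is a point where $\tilde u_B-\tilde u\le-\frac12\varphi\tilde u$. It is interior, because $\tilde u_B=\tilde u$ on $\partial B$. Fix a small $\delta$. By (17), (22) and (23), the left side of (22) is negative at some $x_1\notin E_\delta$. There $\tilde u(x_1)\approx s^{-a}$ and $\tilde u_B(x_1)\le(1+C\varphi_1)\tilde u(x_1)$.

Now apply (17) at $x_1$. The negative part of the integral is $O(\varphi_1s^{-a})$, by (22) and (23). Hence so is the positive part. ∎

In particular $(\max u)^{-1/a}\lesssim s$, so $\varphi_1\approx|x_1|+s$.

### 5.4 The contact is a bubble

**Lemma 10.** We have $s\approx\lambda$ and $|x_1|+|x_\zeta|\lesssim\lambda$. In the sphere picture at $\zeta$, the measure $\mu$ tends to $d\omega$ in total variation. Also $\tilde u/U_\zeta\to1$ locally uniformly on the open hemisphere corresponding to $B$.

*Proof.* Rescale by $\bar u(x)=s^a\tilde u(x_1+sx)$ and $\bar d(x)=d(x_1+sx)/s$. The rescaled balls converge to a ball or half-space $B_\infty=\{d_\infty>0\}$. By (18), (21) and interior estimates for potentials, $\bar u\to u_\infty$ in $C^1_{\rm loc}(B_\infty)$, with $0<u_\infty\lesssim d_\infty^{-a}$. By (17) and (21),
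$$\bar u_B-\bar u=O(\varphi_1)\quad\text{in }L^1_{\rm loc}(B_\infty).\tag{24}$$

**Step 1: a perturbation principle.** Suppose we have good balls $B'$ that are given after rescaling by $\{\bar d+\delta(m+o(1))>0\}$. Here $m$ is a fixed polynomial, the error tends to zero coefficientwise, $\delta\to0$ and $\delta/\varphi_1\to\infty$. We allow their bases to be $\xi+O(\varphi_1)$. This changes the inner product and the function $\bar u$ locally by factors $1+O(\varphi_1)$.

In the rescaled variables, away from the centre,
$$\iota_{B'}\circ\iota_B=\mathrm{id}+2\delta Y+o(\delta),\qquad Y=d_\infty\nabla m-m\nabla d_\infty.$$
Goodness of $B'$ at the point $\iota_{B'}\iota_Bx$ gives $\bar u+2\delta\mathcal D_Y\bar u+o(\delta)\le(1+C\varphi_1)\bar u_B$. By (24),
$$\mathcal D_Yu_\infty\le0\quad\text{on }B_\infty.\tag{25}$$

*This is impossible if $m$ is a positive constant.* For a ball, (25) fails at the centre. For a half-space, it makes $u_\infty$ nondecreasing with depth, contrary to $0<u_\infty\lesssim d_\infty^{-a}$. It is also impossible if $m=c|x-x_0|^2$ with $c>0$ and $x_0\in\partial B_\infty$, since an inversion centred at $x_0$ reduces this to the half-space case.

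**Step 2: locating $\zeta$.** Put $r_*^2=\lambda^2+s^2+|x_1-x_\zeta|^2\lesssim R^2$ and $\delta_*=r_*^2/(|V|s)$. We claim that
$$\delta_*/\varphi_1\to\infty\quad\Longrightarrow\quad r_*\approx s\approx\lambda.\tag{26}$$
If not, then $r_*^2/(\lambda s)\to\infty$. Use (20) with $z''=(x_1,s)$, and choose $\vartheta$ so that $\varphi_1\ll\vartheta\delta_*\ll1$. The bracket in (20), divided by $r_*^2$ and rescaled, converges to a polynomial $m$. If $r_*/s\to\infty$, then $m$ is a positive constant. Otherwise $\lambda/s\to0$ and $m=c|x-x_0|^2$ with $x_0\in\partial B_\infty$. Both contradict Step 1.

It follows that $\delta_*\to0$ in all cases: either $\delta_*\lesssim\varphi_1$, or $\delta_*\approx\lambda/|V|\le1/\Lambda$.

**Step 3: locating the base.** Let $y_1$ be the point with affine coordinate $x_1$, and put $\rho=|y_1-\xi|$. Suppose $\rho/s\to\infty$. Then $\varphi_1\approx\rho$. Also $r_*=o(\rho)$, since by (26) either $r_*\approx s$, or $r_*\le|V|\delta_*\lesssim|V|\rho$.

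Move the base to $\xi'=\xi+\epsilon(y_1-\xi)$, where
$$\epsilon\rho^2=N(r_*^2+|V|s\rho),\qquad\delta:=\frac{\epsilon\rho^2}{|V|s}=N(\delta_*+\rho).$$
Since $\Lambda r_*\lesssim|V|\to0$, we can let $N\to\infty$ so slowly that $\epsilon$, $\delta$ and $\Lambda\epsilon\rho$ all tend to $0$.

We have $\Phi_{\xi'}=\Phi_\xi-b$, where $b(y)=2\epsilon(y_1-\xi)\cdot(y-\xi)-\epsilon^2\rho^2$ is affine. Let $|\cdot|'$ be the norm of $g(\xi')+dt^2$, which is $(1+O(\epsilon\rho))|\cdot|$. By (19), the inequality
$$V\cdot(z-\zeta)+\tfrac\Lambda2|z-\zeta|'^2+\lambda^{2+\eta/2}-b<0$$
defines the half-ball of a good pair with base $\xi'$.

After rescaling, this ball is $\{\bar d+\delta(2+o(1))>0\}$. Indeed, $b=\epsilon\rho^2(2+o(1))$ on bounded rescaled sets, while $\lambda^2+\Lambda\epsilon\rho\,r_*^2=o(\epsilon\rho^2)$. This contradicts Step 1.

Hence $\rho\lesssim s$. Then $\delta_*/\varphi_1\gtrsim1/|V|\to\infty$, and (26) gives the first assertion of the lemma.

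**Step 4: the limit.** Use (20) with $\vartheta=1$ and $z''$ at a fixed distance $r$ from $\zeta$, in any direction $\sigma$. Here $\delta\approx\lambda/|V|$, so Step 1 applies. Letting $r\to0$ and using (2), we obtain (25) for $m=m_\zeta\,\sigma\cdot\omega$. Replacing $\sigma$ by $-\sigma$ gives equality.

Let $\nu$ be the outward unit normal of the hemisphere at $\zeta$, and write $\omega_\nu=\nu\cdot\omega$. Then $d/m_\zeta=-\omega_\nu$. So in the sphere picture, $Y$ is the rotation field of the $(\nu,\sigma)$-plane. These fields span the tangent space wherever $\omega_\nu\neq0$. Therefore $v=\tilde u/U_\zeta$ tends to a constant $v_\infty>0$, locally uniformly on $\{\omega_\nu<0\}$. By (24), $v\to v_\infty$ in measure on $S^n$.

The mass of $\mu$ is bounded, since $v=K\mu$ is bounded at one point. So $v\to v_\infty$ in $L^1$, and $\mu\to v_\infty d\omega$ weakly because $K$ is injective. On the lower hemisphere the limit is also $v_\infty^pd\omega$, so $v_\infty=1$. Finally, $\kappa v^p\to1$ in measure and the total masses converge. This gives convergence in total variation. ∎

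## 6. The force on the extremal bubble

We now prove Proposition 8. Put $\theta=\lambda/(2|V|)$. Then
$$\theta\to0,\qquad\lambda=o(\theta).$$
Convexity of the barrier will give a gain of relative size $\theta$, while the errors from the curved metric have relative size $\lambda$.

### 6.1 Centring

For $z$ within hyperbolic distance $1$ of $\zeta$, let $\mathbf b(z)$ be the constraint integral in (12), with $\hat u$ replaced by $u$ written in the chart and conformal gauge at $z$. That chart is related to our affine chart by $x\mapsto x_z+x+O(|x|(\lambda+|x|))$. So all weights change by factors $1+O(\lambda\tau)$, and (3) gives
$$\mathbf b(z)=\int_{\mathbb R^n}U_z^p\,\omega_z\,\tilde u\,dx+O(\lambda).$$

This integral is a constant multiple of the hyperbolic gradient of $z\mapsto\int U_z^p\tilde u$. By Lemma 10, that function is $C^2$-close to $\int U_z^pU_\zeta$, which has a nondegenerate maximum at $\zeta$. By degree theory, $\mathbf b(z')=0$ for some $z'$ at hyperbolic distance $o(1)$ from $\zeta$.

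For $z$ on the hemisphere over $B$, the normal component of the integral is $p^{-1}\int\omega_\nu\,d\mu$ in the sphere picture at $z$. This is $O(\lambda)$ by (21), because $\Gamma(x_1,\cdot)\gtrsim\lambda^{-a}U_z|\omega_\nu|$. By nondegeneracy, $z'$ is within hyperbolic distance $O(\lambda)$ of a point $\zeta'$ of the hemisphere.

**We use the sphere picture at $\zeta'$ from now on.** Let $\nu$ be the outward normal at $\zeta'$, so that $B=\{\omega_\nu<0\}$. Put $U=U_{\zeta'}$ and $v=\tilde u/U$. Let $(\hat u,\hat\rho,\mathbf c)$ be the solution of (12) at $z'$, transferred to $(M,g)$, with $\hat\rho$ extended by zero.

### 6.2 A formula for the multiplier

Write $t_+^p=\beta(t)+\gamma(t)$, where $\beta(0)=0$ and $\beta'(t)$ is $pt_+^{p-1}$ times a smooth cutoff equal to $1$ for $t\le2$ and to $0$ for $t\ge3$. Then $\beta$ is bounded, while $\gamma$ is nondecreasing and vanishes for $t\le2$. In the sphere picture, define
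$$\alpha=(u^p-\hat\rho)^\flat,\qquad\psi=K\alpha,\qquad\mu_e=\kappa\gamma(v)\,d\omega+\mu_{\rm far},\qquad\varepsilon=\|\mu_e\|+\lambda^n.$$
Norms of measures are total variation norms. The positive measure $\mu_e$ represents everything outside the chosen bubble. By Lemmas 5 and 10, $\|\alpha\|\to0$.

Put $\mathcal N(t)=\beta(1+t)-1$. We claim that
$$\alpha=\mathcal N(\psi)+\mu_e-\mathbf c\cdot\omega+\mathsf r,\qquad\|\mathsf r\|\lesssim\lambda(\|\alpha\|+|\mathbf c|)+\lambda^n,\qquad\Big|\int\omega\,d\alpha\Big|\lesssim\lambda\|\alpha\|.\tag{27}$$

On $|x|<r_1$, put $v_1=u/U$ and $\hat v=\hat u/U$. Then $\hat v=1+O(\lambda\tau)$, and $|\hat v-1|\le\frac14$ since $r_1$ is small. By (16),
$$v_1-\hat v=\psi+O(\lambda\tau)K|\alpha|.\tag{28}$$
In particular, $v\lesssim K|\alpha|$ wherever $v>2$ or $v_1>2$.

In this region the density of $\alpha$ is $\kappa_0(v_1^p-\hat v^p)-\mathbf c\cdot\omega+O(\lambda\tau|\mathbf c|)$. We have
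$$\kappa_0\big(\beta(v_1)-\beta(\hat v)\big)=\mathcal N(\psi)+O(\lambda\tau)K|\alpha|,\qquad\kappa_0\gamma(v_1)=\kappa\gamma(v)+O(\lambda\tau)K|\alpha|.$$
The first identity follows from (28), since $\beta'$ is bounded and $|\beta'(t+t')-\beta'(t)|\lesssim|t'|$ for $|t-1|\le\frac14$. For the second, note that $\kappa_0v_1^p=\kappa v^p$. So the difference equals $\kappa\beta(v)-\kappa_0\beta(v_1)=O(\lambda\tau)$, and it vanishes when $v,v_1\le2$.

These errors are integrated using (3). On $|x|\ge r_1$, both $\hat\rho^\flat$ and $\mathcal N(\psi)$ have mass $O(\lambda^n)$. This proves the bound on $\mathsf r$. The last bound in (27) follows from (28) and (3), since $u$ and $\hat u$ both satisfy the constraint at $z'$.

For some $s'>1$ we have $\|\mathcal N(\psi)-p\psi\|_{L^1}\lesssim\int|\psi|^{s'}=o(\|\alpha\|)$. The kernel and cokernel of $1-pK$ are spanned by the components of $\omega$. Hence (27) gives
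$$\|\alpha\|+|\mathbf c|\lesssim\varepsilon.\tag{29}$$

Let $\psi^*$ be the reflection of $\psi$ in the equator $\{\omega_\nu=0\}$. Then $\mathcal N(\psi)-\mathcal N(\psi^*)=\mathsf w(\psi-\psi^*)$, where $\mathsf w$ is even, bounded, and tends to $p$ in measure. So $f\mapsto K((\mathsf w-p)f)$ has norm $o(1)$ on $C^1$. By perturbation from $\mathsf w=p$, there are an odd function $Z$ and a number $b=o(1)$ with
$$Z=K(\mathsf wZ)+b\,\omega_\nu,\qquad\|Z-\omega_\nu\|_{C^1}=o(1).$$
In particular $Z=(1+o(1))\omega_\nu$. By parity, $\int Z\mathcal N(\psi)=\int\mathsf wZ\psi=\int K(\mathsf wZ)\,d\alpha$. Testing (27) against $Z$ therefore gives
$$(\mathbf c\cdot\nu)\int Z\omega_\nu\,d\omega=\int Z\,d\mu_e+O(\lambda\varepsilon+\lambda^n).\tag{30}$$

### 6.3 The sign

**Lemma 11.** $\int Z\,d\mu_e\ge c\,\theta\|\mu_e\|-o(\theta\varepsilon)$.

*Proof.* For a unit vector $\sigma\perp\nu$, put $L_\sigma=\omega_\nu-\theta(\sigma\cdot\omega-\frac12)$. In (20), take $\vartheta=1/\sinh1$ and $z''$ at distance $1$ from $\zeta'$ in the direction $\sigma$. By (2), this ball is
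$$\{\omega_\nu<\theta(\sigma\cdot\omega-\tanh\tfrac12+o(1))\}.$$
Since $\tanh\frac12<\frac12$, the ball $\{L_\sigma<0\}$ and all its sub-balls are good.

**Step 1: a reflection inequality.** Let $L$ be $\omega_\nu$ or some $L_\sigma$. Let $B'=\{L<0\}=B(q',R')$, with inversion $\iota$, and define $d'$, $\varphi'$, $e'$ for $B'$ as before. Let $j$ be the conformal factor of $\iota$ on $S^n$. The explicit formula for the inversion gives
$$j=1+O(\theta|L|),\qquad L\circ\iota=-jL,\qquad\sigma\cdot\iota(\omega)=\sigma\cdot\omega+O(\theta|L|).\tag{31}$$
Suppose that $f$ satisfies $fL\ge0$, $|f|\lesssim|L|$ and $|f+f\circ\iota|\lesssim\theta L^2$. We claim that
$$\int f\,d\mu_e\ge-o(\theta\varepsilon).\tag{32}$$

Discard $\mu_{\rm far}$, which lies where $f\ge0$, and reflect the exterior of $B'$ into $B'$. Goodness gives $v\circ\iota\ge(1-C\varphi'-C\theta|L|)v$ on $B'$, and $\kappa\circ\iota\ge1-Ce'$. Points where $v\le2$ contribute nonnegatively. Hence
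$$\int f\,d\mu_e\ge-C\int_{B'\cap\{v>2\}}\big(|L|e'+\theta L^2\big)v^p\,d\omega.$$

On this set $L=o(1)$, by Lemma 10. The sphere $\partial B'$ passes within $O(\lambda)$ of the origin, so $d',\varphi'\lesssim\lambda+|x|$. Since $|L|\approx d'/m_{\zeta'}$, we get $|L|e'\lesssim\lambda R'/|x-q'|$. As $\lambda=o(\theta)$, it remains to show that
$$\int_{B'\cap\{v>2\}}\frac{R'}{|x-q'|}\,v^p\,d\omega\lesssim\varepsilon.$$

Where $|x-q'|\ge R'/2$, use $v^p\lesssim\gamma(v)+K|\alpha|$ and (29). Where $|x-q'|<R'/2$, we have $\tilde u^{p-1}\lesssim R'^{-2k}$ by (18), so $v^pd\omega\lesssim R'^{-2k}U^2K|\alpha|\,dx$. Also $\lambda+|x-x_{\zeta'}|\approx R'$ there. Thus a unit mass of $|\alpha|$ at $w$ contributes at most a constant times
$$R'^{1-2k}\int_{|x-q'|<R'/2}\frac{|x-w|^{-2a}}{|x-q'|}\Big(1+\frac{|w-q'|}{R'}\Big)^{2a}dx\lesssim1.$$
With (29), this proves (32).

**Step 2: averaging.** Put $\chi_\sigma=(\sigma\cdot\omega-\frac34)_+$. By (31), we may apply (32) to $f=L_\sigma\chi_\sigma$. This gives
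$$\int\omega_\nu\chi_\sigma\,d\mu_e\ge\frac\theta4\int\chi_\sigma\,d\mu_e-o(\theta\varepsilon).$$
Let $\bar\chi$ be the average of $\chi_\sigma$ over $\sigma$. It is even in $\omega_\nu$, lies in $[0,\frac14]$, and is at least $c>0$ on $\{|\omega_\nu|\le\frac12\}$. Hence
$$\int\omega_\nu\bar\chi\,d\mu_e\ge c\,\theta\,\mu_e\{|\omega_\nu|\le\tfrac12\}-o(\theta\varepsilon).$$

It remains to integrate $Z-\omega_\nu\bar\chi$. Its restriction to $\{|\omega_\nu|\le\frac12\}$ satisfies the hypotheses of (32) with $L=\omega_\nu$. On $\{\omega_\nu>\frac12\}$ it is at least $\frac14$. On $\{\omega_\nu<-\frac12\}$ the measure $\mu_e$ vanishes, by Lemma 10. Adding these estimates proves the lemma. ∎

### 6.4 Proof of Proposition 8

By (30), Lemma 11 and $\lambda=o(\theta)$,
$$\mathbf c\cdot\nu\ge-C\lambda^n.$$
The points $z'$, $\zeta'$ and $\zeta$ are at Euclidean distance $o(\lambda)$ from each other. Since $|x_\zeta|\lesssim\lambda$, the term $|y-\xi|^2$ in $\Phi_\xi$ and the change of frame each alter $V$ by $O(\lambda)$. So property (a) gives
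$$\mathcal V(z')=V+o(T\lambda)=|V|\nu+o(T\lambda).$$
By (14), $\mathcal VF(z')\le C\lambda^{n-1}+o(T)|\mathbf c|$. By (14) again, $|\mathbf c|\lesssim\lambda|dF(z')|+\lambda^{n+1}$. The scale of $z'$ is $(1+o(1))\lambda$, so the points $z'$ form the required sequence. ∎

## 7. Proofs of the theorems

*Proof of Theorem 1.* If the conclusion fails, then $H_j(0)\neq0$ for some $j\le a$, or $A(0)>0$. Fix $\eta$ as in Proposition 7. Along the sequence given by Proposition 8,
$$T\big(\lambda|dF|+\lambda^{2a}\big)\lesssim o(T)\,\lambda|dF|+\lambda^{n-1}.$$
This is impossible, because $n-1>2a$. ∎

*Proof of Theorem 2.* For $n\le2k+4$, the three statements are contained in [12], [8] and [10] respectively. Let $n\ge2k+5$.

Under (G) and (M), Theorem 1 excludes blow-up. So the solutions are bounded, and hence bounded in $C^1$. The equation $u=G(u^p)$ gives $\max u\ge c$, and then $\min u\gtrsim\int u^p\ge c'$. Elliptic regularity gives compactness in $C^\infty$. This proves case 3.

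It remains to verify (G) and (M) in cases 1 and 2. This is known (see [8, 10]), and we recall why it holds in every dimension. Let $o$ be a point where $H_j=0$ for $j\le a$. Let $G_L>0$ be the Green function of the conformal Laplacian with pole $o$, and put $\hat g=G_L^{4/(n-2)}g$.

*Case 1.* Hypothesis (G) follows from the positivity of the Yamabe constant. The metric $\hat g$ is scalar-flat and asymptotically flat of order greater than $(n-2)/2$. Its ADM mass is a positive multiple of $A$, because the terms $H_j$ contribute nothing to the mass integral [12, 14]. By the positive mass theorem [5, 13], this mass is positive unless $\hat g$ is Euclidean. In that case $M$ is conformal to the round sphere.

*Case 2.* Hang and Yang [11] proved (G) under these hypotheses. They also proved the identity
$$P\big(G_L^{\frac{n-4}{n-2}}\big)=c_1\delta_o-f,\qquad f=c_2\,G_L^{\frac{n-4}{n-2}}\,|\mathrm{Ric}_{\hat g}|_g^2\in L^1,\qquad c_1,c_2>0.$$
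Thus $c_1G(o,\cdot)=G_L^{(n-4)/(n-2)}+Gf$.

Work in the conformal normal gauge at $o$, and apply (5) to the conformal Laplacian. Since all invariants of weight between $1$ and $n-4$ vanish, the spherical mean of $G_L^{(n-4)/(n-2)}$ is $cr^{4-n}+O(r)$. Hence $c_1A\ge(\inf G)\int f$. This is positive unless $\hat g$ is Ricci-flat. In that case $\hat g$ is Euclidean by the Bishop–Gromov theorem, and $M$ is conformal to the round sphere. ∎
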